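\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\oT}{\overline{T}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\spa}{\operatorname{span}}
\newcommand{\qf}[1]{\langle #1\rangle}
\newcommand{\pff}[1]{\langle\!\langle #1\rangle\!\rangle}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{ques}[prop]{Question}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}
\newtheorem{exam}[prop]{Example}

\title[Quadrics and Noether's problem]{Quadrics, Noether's problem, and reduction modulo primes}
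\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a finite $2$-group whose field of invariants is rational over every algebraically closed field of positive characteristic, but not stably rational over $\bC$. We also construct an action of a finite $2$-group on a smooth quadric that is linearizable in every odd characteristic, but not stably linearizable over $\bC$.
\end{abstract}

\maketitle

\section{Introduction}

A finite group has the same representation theory over all algebraically closed fields of characteristic prime to its order. One might expect the same of the birational geometry of its representations and of their invariant quadrics. The standard obstructions support this expectation. Saltman's counterexamples to Noether's problem \cite{Sal} work in every such characteristic, and the formulas of Bogomolov \cite{Bog} and Peyre \cite{Pey} for unramified cohomology are expressed through the cohomology of the group. Fixed points of abelian subgroups \cite{RY} and Amitsur invariants \cite{STZ} of a quadric can be read off from the representation.

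Hassett and Tschinkel \cite{HT} introduced equivariant Witt rings and Pfister forms in order to study group actions on quadrics of arbitrary dimension. The basic problem is to decide which actions are stably linearizable. It reduces to $2$-groups \cite{DR}. For quadric threefolds it has been solved: it is necessary and sufficient that every abelian subgroup have a fixed point \cite{CTZ}, see also \cite{HTlow}.

We show that, in general, neither this problem nor Noether's problem has an answer that is independent of the characteristic. In fact, the answer over $\bC$ can differ from the answer modulo {\em every} prime not dividing the order of the group. Let $D_4$ be the dihedral group of order eight.

\begin{theo}\label{theo:quadric}
For some $n$, there is a smooth quadric $X\subset \bP(V)$ over $\bZ[1/2]$, invariant under a linear action of $G=D_4^n$ on $V$, with the following properties. Let $k$ be an algebraically closed field of characteristic $\neq 2$. Then $G$ acts generically freely on $X_k$, and:
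\begin{enumerate}
\item if $k$ has odd characteristic, the action is linearizable;
\item if $k$ has characteristic zero, there is no equivariant rational map from a linear representation to $X_k$. In particular, the action is not stably linearizable.
\end{enumerate}
\end{theo}

For a finite group $H$, let $k(H)=k(x_h: h\in H)^H$ be the field of invariants of the regular representation. Noether's problem asks whether it is rational over $k$.

\begin{theo}\label{theo:noether}
There is a finite $2$-group $H$, of nilpotency class two and exponent four, such that for an algebraically closed field $k$:
\begin{enumerate}
\item if $k$ has positive characteristic, $k(H)$ is rational over $k$;
\item if $k$ has characteristic zero, $k(H)$ is not retract rational, and thus not stably rational, over $k$.
\end{enumerate}
\end{theo}

We know of no earlier group for which Noether's problem has different answers over two algebraically closed fields of characteristic prime to its order. Our groups are effectively constructible but very large, and we make no attempt to minimize them.

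The obstruction in characteristic zero comes from the prime two, where the action is wild. A field of characteristic zero has a valuation with residue characteristic two, and a field of odd characteristic does not. The constructions in odd characteristic come from elliptic curves, all of which have extra endomorphisms over $\overline{\bF}_p$. To bring both to bear on finite groups, we encode arbitrary linear algebra over $\bZ$ in sets of characters of $D_4^n$.

Section~\ref{sect:twists} describes the relevant twisted forms and the obstruction at two. In Section~\ref{sect:isog} we find finitely many forms of rank four, at least one of which becomes isotropic modulo any odd prime. The encoding is carried out in Section~\ref{sect:words}, and Theorem~\ref{theo:quadric} follows in Section~\ref{sect:lin}. Section~\ref{sect:pfister} converts anisotropy into unramified cohomology, using Pfister neighbors. Section~\ref{sect:noether} contains the proof of Theorem~\ref{theo:noether} and an application to stable Witt rings.

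\section{Quadratic forms and twists}
\label{sect:twists}

Unless stated otherwise, $k$ is algebraically closed of characteristic $\neq 2$, all fields contain $k$, and quadratic forms are non-degenerate.

\subsection*{Background on quadratic forms}
We write $\qf{a_1,\ldots,a_d}$ for a diagonal form and
$$\pff{a_1,\ldots,a_n}=\qf{1,-a_1}\otimes\cdots\otimes\qf{1,-a_n}$$
for a Pfister form. For a form $\varphi$ of dimension $\ge 3$ over $F$, let $F(\varphi)$ be the function field of the projective quadric $\{\varphi=0\}$. We use Witt cancellation and the following facts \cite[Chs.~VI, VII, IX, X]{Lam}.
\begin{itemize}
\item[(Q1)] An anisotropic form stays anisotropic over purely transcendental extensions and, by Springer's theorem, over finite extensions of odd degree.
\item[(Q2)] If $\varphi$ is isotropic then $F(\varphi)/F$ is purely transcendental.
\item[(Q3)] An isotropic Pfister form is hyperbolic. If an anisotropic form $\pi$ becomes hyperbolic over $F(\varphi)$ then a scalar multiple of $\varphi$ is a subform of $\pi$.
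\item[(Q4)] Let $F$ be complete for a discrete valuation trivial on $k$, with uniformizer $\varpi$. Let $\varphi_1,\varphi_2$ be diagonal forms with unit entries. Then $\varphi=\varphi_1\perp\varpi\varphi_2$ is anisotropic if and only if the reductions of $\varphi_1$ and $\varphi_2$ are. In this case $\dim(\varphi_1)$ depends only on the isometry class of $\varphi$.
\end{itemize}

\subsection*{Generic twists}
Let $G$ be a finite $2$-group and $W$ a faithful representation, and put $F=k(W)^G$. Let $(V,q)$ be a representation with an invariant quadratic form, and $X=\{q=0\}\subset\bP(V)$. The equivariant rational maps $W\dashrightarrow V$ form an $F$-vector space of dimension $\dim(V)$. The quadratic form induced on it by $q$ is the {\em generic twist} of $q$, see \cite{DR} and \cite[\S 8]{HT}.

Let $W'$ be any other representation. By the No-Name Lemma, $k(W\times W')^G$ is purely transcendental over $F$. By Galois descent, an equivariant rational map $W'\dashrightarrow X$ gives a non-trivial zero of the generic twist over this field. Thus no such map exists when the generic twist is anisotropic.

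\subsection*{Dihedral groups}
The group $D_4$ acts on $U=\bA^2_{s,t}$ by signed permutations. Put
\begin{equation}\label{eqn:xieta}
N=s^2+t^2,\quad \xi=\frac{2st}{N},\quad \eta=\frac{s^2-t^2}{N},\qquad\text{so that}\quad \xi^2+\eta^2=1.
\end{equation}
The invariants of the center $\{\pm1\}$ are $k(N,\xi,\eta)$. The quotient $D_4/\{\pm 1\}\simeq C_2^2$ fixes $N$ and changes the signs of $\xi$ and $\eta$ independently. Hence
$$k(U^n)^{D_4^n}=k(x_1,\ldots,x_n,N_1,\ldots,N_n),\qquad x_i=\xi_i^2,\quad 1-x_i=\eta_i^2.$$

\begin{defi}
A {\em word} is a polynomial
$$w=\prod_{i\in I}x_i\prod_{j\in J}(1-x_j),\qquad I\cap J=\emptyset.$$
A finite set of words $S$ is {\em independent} if its elements are linearly independent modulo $2$. We write $q_S$ for the diagonal form whose entries are the elements of $S$.
\end{defi}

The function $\sqrt{w}:=\prod_{i\in I}\xi_i\prod_{j\in J}\eta_j$ transforms by a character $\chi_w:D_4^n\to\{\pm1\}$. Thus $q_S$ is the generic twist of the sum of squares on $\oplus_{w\in S}\chi_w$.

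\subsection*{Reduction modulo two}
A polynomial is {\em multilinear} if it has degree at most one in each variable. Words are multilinear.

\begin{prop}\label{prop:aniso}
Let $S$ be an independent set of words in $x_1,\ldots,x_n$. If $k$ has characteristic zero then $q_S$ is anisotropic over $k(x_1,\ldots,x_n)$.
\end{prop}

\begin{proof}
Suppose that $\sum_{w\in S} wf_w^2=0$, with polynomials $f_w$ not all zero. Extend the $2$-adic valuation to $k$, and let $\kappa$ be the residue field. After dividing by a coefficient of minimal valuation, the $f_w$ have integral coefficients and their reductions $\bar f_w$ are not all zero.

The ring $\kappa[x_1,\ldots,x_n]$ is free over $B=\kappa[x_1^2,\ldots,x_n^2]$, with basis the multilinear monomials. The coordinate vectors of the reductions $\bar w$ in this basis have entries in $\bF_2$ and are linearly independent over $\bF_2$, hence over $B$. Since $\kappa$ has characteristic two, $\bar f_w^2\in B$. So $\sum \bar w\bar f_w^2=0$ forces all $\bar f_w$ to vanish, a contradiction.
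\end{proof}

\section{Isogenies and forms of rank four}
\label{sect:isog}

For elements $\lambda,\mu$ of a commutative ring, and variables $u,v$, put
\begin{equation}\label{eqn:rank4}
q_{\lambda,\mu}=\qf{\,1,\ uv,\ (u-1)(v-1),\ (u-\lambda)(v-\mu)\,}.
\end{equation}
The matrix expressing the four entries in the basis $1,uv,u,v$ has determinant $\lambda-\mu$.

\subsection*{Isogenies of odd degree}
For $\lambda\in k\setminus\{0,1\}$, consider the elliptic curve
$$E_\lambda:\quad y^2=z(z-1)(z-\lambda),$$
with its points of order two ordered as $(0,0),(1,0),(\lambda,0)$. Every elliptic curve over $k$ with such an ordering is isomorphic to some $E_\lambda$. Reordering the points changes $\lambda$ by the corresponding element of the group $\fS_3$ generated by $\lambda\mapsto 1-\lambda$ and $\lambda\mapsto 1/\lambda$. We write $\lambda\sim\mu$ if there is an isogeny $E_\lambda\to E_\mu$ of odd degree that respects the orderings.

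\begin{prop}\label{prop:lattes}
If $\lambda\sim\mu$ then $q_{\lambda,\mu}$ is isotropic over $k(u,v)$.
\end{prop}

\begin{proof}
Let $\psi$ be the isogeny and $m$ its inseparable degree, which is odd. There is an $f\in k(z)$ of degree $\deg(\psi)$ with $z\circ\psi=f\circ z$. Let $(e,e')$ be one of the pairs $(0,0),(1,1),(\lambda,\mu)$. We claim that
\begin{equation}\label{eqn:squares}
f(z)-e'\in (z-e)\cdot k(z)^{\times2}.
\end{equation}
Take $c\in k$ and $Q\in E_\lambda$ with $z(Q)=c$. The order of $(z-e')\circ\psi$ at $Q$ is $\pm 2m$ if $\psi(Q)$ is $(e',0)$ or the origin, and is zero otherwise. If $c\notin\{0,1,\lambda\}$, this is also the order of $f-e'$ at $c$, which is therefore even. If $c\in\{0,1,\lambda\}$, it is twice the order of $f-e'$ at $c$. The latter is then $m$ for $c=e$, and zero for the other two values of $c$. This proves \eqref{eqn:squares}.

Setting $v=f(z)$ makes $k(u,z)$ an extension of $k(u,v)$ of odd degree. By \eqref{eqn:squares}, $q_{\lambda,\mu}$ becomes isometric over this extension to
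$$\qf{\,1,\ uz,\ (u-1)(z-1),\ (u-\lambda)(z-\lambda)\,}.$$
These four entries lie in the span of $1$, $u+z$, $uz$, so they are linearly dependent over $k$. As constants are squares, the form is isotropic. We conclude by (Q1).
\end{proof}

\subsection*{Elliptic curves over finite fields}

\begin{prop}\label{prop:dichotomy}
Let $p$ be odd, $k=\overline{\bF}_p$, and $\lambda\in k\setminus\{0,1\}$. At least one of the following holds:
\begin{enumerate}
\item $\lambda\sim\sigma\lambda$ for some $1\neq\sigma\in\fS_3$;
\item $\left(\frac{1-\delta}{1+\delta}\right)^2\sim\sigma\lambda$ for some $\sigma,\tau\in\fS_3$ and $\delta\in k$ with $\delta^2=\tau\lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $E=E_\lambda$. By Deuring's theorem, $\End(E)$ is free of rank two or four over $\bZ$ \cite[Th.~V.3.1]{Sil}. Choose $\phi\notin\bZ+2\End(E)$. An endomorphism that kills $E[2]$ is divisible by $2$. Hence none of the endomorphisms $\phi+m$, $m\in\bZ$, acts on $E[2]$ as a scalar. Write
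$$\deg(\phi+m)=m^2+tm+d,\qquad t,d\in\bZ.$$

If $d$ is odd or $t$ is even then $\phi$ or $\phi+1$ has odd degree. It permutes the points of order two non-trivially, and this gives (1).

Otherwise, $\deg(\phi)=d$ and $\deg(\phi+2)=d+2t+4$ are even and distinct modulo $4$. So one of the two endomorphisms has degree $\equiv 2\pmod 4$. As $p$ is odd, its kernel contains a point $P$ of order two, and it induces an isogeny $E/\qf{P}\to E$ of odd degree. Choose $\tau$ so that $(E,P)\simeq(E_{\tau\lambda},(0,0))$, and write $\tau\lambda=\delta^2$. In terms of $z'=z+\delta^2/z$ and $y'=y(1-\delta^2/z^2)$, the quotient by $(0,0)$ is
$$y'^2=(z'-1-\delta^2)(z'+2\delta)(z'-2\delta).$$
Its Legendre parameter is $(1-\delta)^2/(1+\delta)^2$. An isogeny of odd degree is bijective on $2$-torsion, so reordering the points of $E$ gives (2).
\end{proof}

\subsection*{All odd primes at once}

\begin{prop}\label{prop:ring}
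There exist a commutative ring $R$, free of finite rank over $\bZ$, and elements $\lambda,\mu\in R$ such that:
\begin{itemize}
\item $\lambda-\mu$ is invertible in $R/2R$;
\item for every odd prime $p$ there is a homomorphism $\theta:R\to\overline{\bF}_p$ for which $q_{\theta(\lambda),\theta(\mu)}$ is isotropic over $\overline{\bF}_p(u,v)$.
\end{itemize}
\end{prop}

\begin{proof}
Let $A=\bZ[\epsilon]/(\epsilon^3-\epsilon-1)$. Since $\epsilon(\epsilon-1)(\epsilon+1)=1$, the elements $\sigma\epsilon$ and $1-\sigma\epsilon$ are units of $A$ for all $\sigma\in\fS_3$. We have $A/2A=\bF_8$, and $\epsilon$ generates this field. Non-trivial elements of $\fS_3=\mathrm{PGL}_2(\bF_2)$ have all their fixed points in $\bP^1(\bF_4)$. Thus $\epsilon-\sigma\epsilon$ is invertible modulo $2$ for $\sigma\neq1$.

For $\tau\in\fS_3$, let $A_\tau=A[\delta]/(\delta^2-\tau\epsilon)$. The element $1+\delta$ divides $1-\tau\epsilon$, so it is a unit, and we may put
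$$\nu_\tau=\left(\frac{1-\delta}{1+\delta}\right)^2\in A_\tau.$$
Since $\nu_\tau\equiv 1\pmod 2$, the difference $\nu_\tau-\sigma\epsilon$ is invertible modulo $2$ for every $\sigma$.

Let $(R,\lambda,\mu)$ be the product of the triples
$$(A,\epsilon,\sigma\epsilon),\quad \sigma\neq 1,\qquad\text{and}\qquad (A_\tau,\nu_\tau,\sigma\epsilon),\quad\sigma,\tau\in\fS_3.$$
The first property has been checked. Given $p$, apply Proposition~\ref{prop:dichotomy} to a root of $\epsilon^3-\epsilon-1$ in $\overline{\bF}_p$. It yields a homomorphism $\theta$, factoring through one of the factors of $R$, with $\theta(\lambda)\sim\theta(\mu)$. The second property follows from Proposition~\ref{prop:lattes}.
\end{proof}

\section{Expansions in words}
\label{sect:words}

The last entry of \eqref{eqn:rank4} is not a word. We could write it as a linear combination of words in $u$ and $v$, but this would destroy independence. The remedy is to use many auxiliary variables.

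\subsection*{Definitions and basic properties}
Fix an infinite supply of variables. For a finite set $Y$ of variables, let $T(Y)$ be the group of multilinear polynomials in $Y$ with integer coefficients, and put $\oT(Y)=T(Y)\otimes\bF_2$. We write $\spa_2$ for the $\bF_2$-span of reductions modulo $2$. In this section, all monomials are multilinear.

\begin{defi}
Let $h_1,\ldots,h_d\in T(Y)$ be linearly independent modulo $2$. An {\em expansion} of $(h_1,\ldots,h_d)$ over $Y$ is an independent set of words $S=S_1\sqcup\cdots\sqcup S_d$, which may involve {\em auxiliary} variables outside $Y$, such that
\begin{itemize}
\item each $h_i$ is an integral linear combination of the elements of $S_i$;
\item $\spa_2(S)\cap\oT(Y)=\spa_2(h_1,\ldots,h_d)$.
\end{itemize}
A polynomial $h$ is {\em expandable} if it is non-zero modulo $2$ and has an expansion.
\end{defi}

The variables that do not occur in the $h_i$ may be renamed so as to avoid any given finite set. It follows that the existence of an expansion does not depend on $Y$. Words are expandable, and so is the negative of an expandable polynomial.

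\begin{lemm}\label{lemm:sum}
If $h_1,\ldots,h_d\in T(Y)$ are expandable and linearly independent modulo $2$, then $(h_1,\ldots,h_d)$ has an expansion.
\end{lemm}

\begin{proof}
Choose expansions $S_i$ of the $h_i$ over $Y$, with pairwise disjoint sets of auxiliary variables. Suppose that $g_i\in\spa_2(S_i)$ and $\sum g_i\in\oT(Y)$. The auxiliary variables of $S_i$ occur neither in the sum nor in the other summands, so they do not occur in $g_i$. Thus $g_i\in\spa_2(h_i)$. If moreover $\sum g_i=0$ then all $g_i$ vanish, by the independence of the $h_i$. So the $S_i$ are disjoint and their union is an expansion.
\end{proof}

A single new variable allows us to intersect two planes.

\begin{lemm}\label{lemm:meet}
Suppose that
$$h=f_1+f_2=g_1+g_2,$$
where $f_1,f_2,g_1,g_2\in T(Y)$ are expandable and $f_1,f_2,g_1$ are linearly independent modulo $2$. Then $h$ is expandable.
\end{lemm}

\begin{proof}
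The spaces $\spa_2(f_1,f_2)$ and $\spa_2(g_1,g_2)$ are distinct planes, which meet in the line $\spa_2(h)$. By Lemma~\ref{lemm:sum}, there are expansions $S'$ of $(f_1,f_2)$ and $S''$ of $(g_1,g_2)$ over $Y$. We take their auxiliary variables to be disjoint. For a new variable $z$, put
$$S=zS'\cup(1-z)S''.$$
Then $h=zh+(1-z)h$ is an integral combination of the elements of $S$.

An $\bF_2$-linear combination of the elements of $S$ has the form
$$zf+(1-z)g=g+z(f-g),\qquad f\in\spa_2(S'),\quad g\in\spa_2(S'').$$
It vanishes only if $f=g=0$, so $S$ is independent. If it lies in $\oT(Y)$ then it equals both $f$ and $g$. It then belongs to both planes, hence to $\spa_2(h)$.
\end{proof}

\begin{exam}
The identity $x+(-y)=(x-1)+(1-y)$ gives the expansion
$$x-y=zx-zy-(1-z)(1-x)+(1-z)(1-y).$$
\end{exam}

\subsection*{Universality}

\begin{prop}\label{prop:expand}
Every multilinear polynomial with integer coefficients that is non-zero modulo $2$ is expandable.
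\end{prop}

\begin{proof}
Each displayed identity below is an application of Lemma~\ref{lemm:meet}, with the terms in the order $f_1,f_2,g_1,g_2$.

First, $a-b$ is expandable for distinct monomials $a,b$. We use induction on the number of variables in which they differ. If there is only one then $\pm(a-b)$ is a word. Otherwise, choose a third monomial $c$ that differs from each of $a$ and $b$ in fewer variables, and use
$$a+(-b)=(a-c)+(c-b).$$

Next, $a+b-c$ is expandable for distinct monomials $a,b,c$, by
$$a+(b-c)=b+(a-c).$$

We now show that $h+y$ is expandable for every multilinear $h$ and every variable $y$ not occurring in $h$. We use induction on the sum of the absolute values of the coefficients of $h$. The case $h=0$ is clear. Otherwise write $h=h_0\pm a$, where $a$ is a monomial of $h$ and the sum is smaller for $h_0$. For new variables $z,z'$ we have
$$h+y=(h_0+z)+(\pm a+y-z)=(h_0+z')+(\pm a+y-z').$$
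The terms are expandable by induction and by the preceding step. The first three are independent modulo $2$, as one sees from the coefficients of $z'$, $y$, and $z$.

Finally, let $h$ be non-zero modulo $2$. For new variables $y,y'$ we have
$$h=(h+y)+(-y)=(h+y')+(-y'),$$
and the first three terms are independent modulo $2$.
\end{proof}

\begin{prop}\label{prop:main}
There is an independent set of words $S$, in variables $x_1,\ldots,x_n$, such that $q_S$ is isotropic over $k(x_1,\ldots,x_n)$ for every algebraically closed field $k$ of odd characteristic.
\end{prop}

\begin{proof}
Let $R,\lambda,\mu$ be as in Proposition~\ref{prop:ring}, and let $g_1,\ldots,g_4\in R\otimes T(u,v)$ be the entries of $q_{\lambda,\mu}$. Choose a $\bZ$-basis $\omega_1,\ldots,\omega_r$ of $R$ and new variables $y_1,\ldots,y_r$. Consider the split injection of abelian groups
$$\iota:R\otimes T(u,v)\to T(u,v,y_1,\ldots,y_r),\qquad \omega_j\otimes g\mapsto y_jg.$$
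Since $\lambda-\mu$ is invertible modulo $2$, the $g_i$ form a basis of $(R/2R)\otimes T(u,v)$ over $R/2R$. So the $4r$ polynomials $h_{ij}=\iota(\omega_jg_i)$ are linearly independent modulo $2$. By Proposition~\ref{prop:expand} and Lemma~\ref{lemm:sum}, they have an expansion $S=\bigsqcup S_{ij}$. Put $S_i=\bigcup_jS_{ij}$.

It suffices to treat $k=\overline{\bF}_p$. Take $\theta$ as in Proposition~\ref{prop:ring}, and extend $\theta$ and $\iota$ linearly over $k$. In the Artinian ring $R\otimes k$, the maximal ideal $\ker(\theta)$ has a non-zero annihilator. Thus there is a non-zero $e=\sum e_j\omega_j\in R\otimes k$ with $ce=\theta(c)e$ for all $c\in R$. With $\ell=\sum e_jy_j\neq0$, we obtain
$$\sum_j e_jh_{ij}=\iota(eg_i)=\ell\cdot\theta(g_i).$$
Hence the non-zero polynomial $\ell\cdot\theta(g_i)$ lies in the $k$-span of $S_i$. Write
$$\ell\cdot\theta(g_i)=\sum_{w\in S_i}c_w^2w,\qquad c_w\in k.$$
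Let $(f_1,\ldots,f_4)$ be a non-trivial zero of $q_{\theta(\lambda),\theta(\mu)}$ over $k(u,v)$, and put $z_w=c_wf_i$ for $w\in S_i$. The $z_w$ are not all zero, and
$$\sum_{w\in S}wz_w^2=\ell\cdot\sum_i\theta(g_i)f_i^2=0.\qedhere$$
\end{proof}

\begin{rema}
Finitely many odd primes can be treated without elliptic curves. If $m$ is their product, take for $S$ an expansion of $(1,\,1+mx)$.
\end{rema}

\section{Linearizability of quadrics}
\label{sect:lin}

Take $S$ as in Proposition~\ref{prop:main}. After multiplying all its words by a new variable, we may assume that $1\notin S$ and that $S\cup\{1\}$ is independent. Let $x_1,\ldots,x_n$ be the variables, $d=|S|$, and $G=D_4^n$. Put
$$V=\mathbf{1}\oplus\bigoplus_{w\in S}\chi_w\oplus U^n$$
and
$$X=\Big\{z_0^2+\sum_{w\in S}z_w^2+\sum_{i=1}^n(s_i^2+t_i^2)=0\Big\}\subset\bP(V).$$
This is a smooth $G$-invariant quadric over $\bZ[1/2]$.

\begin{proof}[Proof of Theorem~\ref{theo:quadric}]
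The affine chart $z_0=1$ of $X_k$ projects equivariantly onto the faithful representation $U^n$. So the action is generically free. Write
$$F=k(U^n)^G=k(x_1,\ldots,x_n,N_1,\ldots,N_n).$$

(1) The functions $z'_w=z_w/\sqrt{w}$ on this chart are invariant, and they generate $k(X)$ over $k(U^n)$. Thus $k(X)^G$ is the function field of the affine quadric
$$\sum_{w\in S}wz_w'^2+1+\sum_{i=1}^nN_i=0$$
over $F$. Its projective closure is defined by $q_S\perp\qf{1+\sum N_i}$, which is isotropic in odd characteristic. By (Q2), we have $k(X)^G=F(y_1,\ldots,y_{d-1})$. Therefore
$$k(X)=k(U^n)(y_1,\ldots,y_{d-1}),$$
with invariant $y_j$. So $X_k$ is equivariantly birational to $\bP(U^n\oplus\mathbf{1}^d)$.

(2) The equivariant rational maps $U\dashrightarrow U$ have the orthogonal basis
$$(s,t),\qquad \xi\eta\cdot(-t,s),$$
because $\xi\eta$ transforms by the determinant of $U$. These vectors have norms $N$ and $Nx(1-x)$. Hence the generic twist of the equation of $X$ is
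$$q_{S\cup\{1\}}\perp N_1\qf{1,x_1(1-x_1)}\perp\cdots\perp N_n\qf{1,x_n(1-x_n)}.$$
In characteristic zero, $q_{S\cup\{1\}}$ is anisotropic over $k(x_1,\ldots,x_n)$ by Proposition~\ref{prop:aniso}. So are the binary forms, since $x_i(1-x_i)$ is not a square. Applying (Q4) to $N_1,\ldots,N_n$ in turn, we find that the generic twist is anisotropic over $F$. As explained in Section~\ref{sect:twists}, this excludes equivariant rational maps from representations to $X_k$.
\end{proof}

\begin{rema}
Every abelian subgroup $A\subset G$ has a fixed point on $X_\bC$. Indeed, $X^A$ is empty exactly when $V|_A$ is a sum of distinct characters of order at most two. This condition does not depend on the characteristic, and $X^A\neq\emptyset$ in odd characteristic by (1) and \cite[Appendix]{RY}. The Amitsur invariants of $X_\bC$ vanish as well, since its Picard group is generated by the linearized bundle $\mathcal{O}(1)$.
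\end{rema}

\section{Generic Pfister neighbors}
\label{sect:pfister}

\subsection*{Enlarging the set of words}

\begin{lemm}\label{lemm:pad}
Every independent set of words is contained in an independent set $S$ of words in $x_1,\ldots,x_n$, for some $n\ge3$, such that
\begin{itemize}
\item $|S|=2^{n-1}+1$;
\item for every $i$, each of $x_i$, $1-x_i$, and $(1-x_i)/x_i$ is a ratio of two elements of $S$.
\end{itemize}
\end{lemm}

\begin{proof}
Suppose that the given set involves $x_1,\ldots,x_{n_0}$, and choose $n$ with $2^{n_0}+6n\le2^{n-1}$. For each $i\le n$, the multilinear monomials in $x_1,\ldots,x_n$ are partitioned into $2^{n-1}$ pairs $\{m,mx_i\}$. Choose three such pairs for every $i$, so that all $3n$ pairs are disjoint and contain no monomial in $x_1,\ldots,x_{n_0}$ alone. This can be done one pair at a time, since fewer than $2^{n-1}$ monomials are excluded at each step.

If $m,m',m''$ label the pairs chosen for $i$, adjoin the words
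$$m,\ mx_i;\qquad m',\ m'(1-x_i);\qquad m''x_i,\ m''(1-x_i).$$
Each of these couples has the same integral span as the corresponding pair of monomials. So the enlarged set is independent, and it has at most $2^{n-1}$ elements. As the monomials span a space of dimension $2^n$, we may adjoin some of them to reach an independent set of the required size.
\end{proof}

\subsection*{The construction}
Fix a set $S=\{w_1,\ldots,w_d\}$ as in Lemma~\ref{lemm:pad}, so that $d=2^{n-1}+1$. Put
$$K=k(x_1,\ldots,x_n),\qquad L_0=K(a_1,\ldots,a_n),\qquad \pi=\pff{a_1,\ldots,a_n},$$
where the $a_i$ are variables. Following Hoffmann \cite{Hof}, we make $q_S$ a subform of $\pi$ in a generic way.

Start with $\pi_0=\pi$. Suppose that we have an isometry
$$\pi\simeq\qf{w_1,\ldots,w_{j-1}}\perp\pi_{j-1}$$
over $L_{j-1}$, with $j\le d$. Put
$$\varphi_j=\pi_{j-1}\perp\qf{-w_j},\qquad L_j=L_{j-1}(\varphi_j).$$
Here $\dim(\varphi_j)=2^n-j+2\ge3$. Over $L_j$ the form $\pi_{j-1}$ represents $w_j$, so $\pi_{j-1}\simeq\qf{w_j}\perp\pi_j$ for a form $\pi_j$, unique up to isometry. Over $L:=L_d$, the form $q_S$ is a subform of $\pi$.

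\begin{prop}\label{prop:tower}
\leavevmode
\begin{enumerate}
\item If $q_S$ is isotropic over $K$ then $\pi$ is hyperbolic over $L$, and $L$ becomes rational over $k$ after adjoining $2^n-2$ variables.
\item If $q_S$ is anisotropic over $K$ then $\pi$ is anisotropic over $L$.
\end{enumerate}
\end{prop}

Part (2) is essentially contained in \cite{Hof}. We include the argument.

\begin{proof}
Let $M=L_0(\pi)$. The equation $\pi=0$ can be solved for $a_n$, so $M$ is purely transcendental over $K$.

Suppose that $\qf{w_1,\ldots,w_j}$ is a subform of $\pi$ over $M$. By Witt cancellation, $\pi_{i-1}$ then represents $w_i$ over $L_{i-1}(\pi)$ for each $i\le j$. So $\varphi_i$ is isotropic over this field. Since $L_i(\pi)=L_{i-1}(\pi)(\varphi_i)$, we conclude from (Q2) that
\begin{equation}\label{eqn:pure}
L_j(\pi)\text{ is purely transcendental over }K.
\end{equation}
Over $M$, the form $\pi$ is hyperbolic of dimension $2^n$, so it contains every form of dimension at most $2^{n-1}$. Thus \eqref{eqn:pure} holds for all $j\le d-1$.

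(1) If $q_S$ is isotropic, it is the sum of a hyperbolic plane and a form of dimension $2^{n-1}-1$. It is therefore a subform of $\pi$ over $M$, and \eqref{eqn:pure} holds for $j=d$ as well. Hence $L(\pi)$ is rational over $k$. Over $L$, the form $\pi$ contains $q_S$, so it is isotropic and thus hyperbolic. By (Q2), $L(\pi)/L$ is purely transcendental, of transcendence degree $2^n-2$.

(2) The form $\pi$ is anisotropic over $L_0$, by (Q4). Suppose that it is anisotropic over $L_{j-1}$ and isotropic over $L_j$, for some $j\le d$. By (Q3), a scalar multiple of $\pi$ is isometric over $L_{j-1}$ to $\varphi_j\perp\psi$, where $\dim(\psi)=j-2$. In the Witt group of $L_{j-1}(\pi)$ we have $\pi=0$, and therefore
$$\qf{w_1,\ldots,w_j}=-\varphi_j=\psi.$$
Comparing dimensions, we see that $\qf{w_1,\ldots,w_j}$ is isotropic over $L_{j-1}(\pi)$. This field is purely transcendental over $K$ by \eqref{eqn:pure}. So $q_S$ is isotropic over $K$, a contradiction.
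\end{proof}

\subsection*{Unramified cohomology}
For a finitely generated field $E/k$, let
$$\rH^n_{nr}(E/k,\bZ/2)\subset\rH^n(E,\bZ/2)$$
be the subgroup of classes whose residues vanish at all discrete valuations of rank one that are trivial on $k$. It is unchanged under purely transcendental extensions of $E$ \cite{CTO}. For $n>0$, it vanishes when $E$ is retract rational over $k$ \cite{Mer}.

The symbol $(b_1)\cup\cdots\cup(b_n)$ depends only on the isometry class of $\pff{b_1,\ldots,b_n}$, and it vanishes if and only if this form is hyperbolic. This is a theorem of Elman and Lam \cite{EL} in Milnor K-theory modulo $2$, and it holds in Galois cohomology by Voevodsky's theorem \cite{Voe}.

\begin{prop}\label{prop:unram}
The class $\alpha=(a_1)\cup\cdots\cup(a_n)$ lies in $\rH^n_{nr}(L/k,\bZ/2)$.
\end{prop}

\begin{proof}
Let $\nu$ be a discrete valuation of $L$, trivial on $k$, and $\widehat L$ the completion. If $\pi$ is isotropic over $\widehat L$ then $\alpha$ vanishes there, and its residue is zero. So assume that $\pi$ is anisotropic over $\widehat L$. Then so is its subform $q_S$.

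If $\nu(x_i)>0$ then $1-x_i$ is a square in $\widehat L$. If $\nu(1-x_i)>0$ then $x_i$ is a square. If $\nu(x_i)<0$ then $(1-x_i)/x_i$ is a square. In each case two entries of $q_S$ differ by a square, by Lemma~\ref{lemm:pad}. Since $-1$ is a square, this contradicts anisotropy. Therefore all $x_i$ and $1-x_i$ are units, and so are all the entries of $q_S$.

Using the relation $\pff{b,b'}\simeq\pff{b,-bb'}$, write $\pi\simeq\pff{b_1,\ldots,b_n}$ over $\widehat L$, where $b_1,\ldots,b_{n-1}$ are units and $b_n$ is a unit or a uniformizer. In the second case, $\pi$ has a diagonalization with exactly $2^{n-1}$ entries of even valuation. A diagonalization extending $q_S$ has at least $2^{n-1}+1$ such entries, which contradicts (Q4). Thus $\alpha$ is a symbol of units over $\widehat L$, and its residue vanishes.
\end{proof}

\section{Noether's problem}
\label{sect:noether}

It remains to realize a purely transcendental extension of $L$ as a field of invariants, for a group that does not depend on $k$.

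\subsection*{Products of conics}
A {\em monomial system} consists of variables $c_1,\ldots,c_m$ and equations
$$\beta_jy_j^2+\gamma_jz_j^2=1,\qquad j=1,\ldots,r,$$
where $\beta_j,\gamma_j$ are Laurent monomials in the $c_i$ and no $\beta_j$ is a square. It is specified by the exponents, so it makes sense for all $k$. Its {\em function field} is that of the product of these $r$ conics over $k(c_1,\ldots,c_m)$.

\begin{prop}\label{prop:group}
For every monomial system there is a subgroup $H\subset C_2^m\times D_4^r$ such that, for every algebraically closed $k$ of characteristic $\neq2$, the field $k(H)$ is purely transcendental over the function field $E$ of the system.
\end{prop}

\begin{proof}
Let $A=C_2^m$ act on $\bA^m$, with coordinates $\sqrt{c_1},\ldots,\sqrt{c_m}$, by sign changes. The monomials $\sqrt{\beta_j}$ and $\sqrt{\gamma_j}$ transform by characters of $A$. Let $H$ consist of the elements $(a,g_1,\ldots,g_r)\in A\times D_4^r$ such that, for every $j$, the element $g_j$ acts on the functions $(\xi_j,\eta_j)$ of \eqref{eqn:xieta} by the same signs as $a$ acts on $(\sqrt{\beta_j},\sqrt{\gamma_j})$. We have a central extension
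$$1\to Z\to H\to A\to1,\qquad Z=\{\pm1\}^r,$$
and a faithful representation $W=\bA^m\oplus U^r$.

The field $k(W)^Z$ is generated by the $\sqrt{c_i}$ and the $N_j,\xi_j,\eta_j$. The functions
$$y_j=\xi_j/\sqrt{\beta_j},\qquad z_j=\eta_j/\sqrt{\gamma_j}$$
are $H$-invariant, and satisfy $\beta_jy_j^2+\gamma_jz_j^2=1$. The field $k(W)^Z$ has degree at most $2^m$ over the subfield generated by the $c_i,y_j,z_j,N_j$. So this subfield is $k(W)^H$. Comparing transcendence degrees gives
$$k(W)^H=E(N_1,\ldots,N_r).$$

The representation $\bA^m$ is a sum of distinct characters that are trivial on $Z$. On the $r$ copies of $U$, the group $Z$ acts by distinct non-trivial characters. Since $\beta_j$ is not a square, $H$ does not act by scalars on the $j$th copy. Thus $W$ is multiplicity free, and hence a summand of the regular representation. By the No-Name Lemma, $k(H)$ is purely transcendental over $k(W)^H$.
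\end{proof}

\subsection*{From quadrics to conics}

\begin{prop}\label{prop:system}
For $S$ and $L$ as in Section~\ref{sect:pfister}, there is a monomial system, independent of $k$, whose function field is purely transcendental over $L$ of transcendence degree at least $2^n-2$.
\end{prop}

\begin{proof}
We construct systems for $j=0,\ldots,d$, each extending the previous one. The function field $E_j$ of the $j$th system will be purely transcendental over $L_j$. Over $E_j$, the form $\pi_j$ will have a diagonalization by monomials in the variables of the system, with exponents independent of $k$.

For $j=0$, take variables $a_i,b_i,b'_i$ and conics
$$b_iy_i^2+b'_iz_i^2=1,\qquad i=1,\ldots,n.$$
Setting $x_i=b_iy_i^2$ identifies $E_0$ with $L_0(y_1,z_1,\ldots,y_n,z_n)$. We have $x_i\equiv b_i$ and $1-x_i\equiv b'_i$ modulo squares. So every word, and every entry of $\pi$, is a monomial modulo squares.

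Suppose that $\pi_{j-1}\simeq\qf{e_1,\ldots,e_l}$ over $E_{j-1}$, with monomials $e_i$. Here $l=2^n-j+1\ge3$. Let $f_1=e_1$, let $f_l$ be the monomial in the $b_i,b_i'$ congruent to $w_j$, and let $f_2,\ldots,f_{l-1}$ be new variables. With new coordinates $y_i,z_i$, adjoin the conics
\begin{equation}\label{eqn:chain}
f_{i-1}y_i^2+e_iz_i^2=f_i,\qquad i=2,\ldots,l.
\end{equation}
Each ratio $f_{i-1}/f_i$ contains a new variable to an odd power. So after dividing by $f_i$ we have a monomial system. Over its function field $E_j$, there are isometries
$$\qf{f_{i-1},e_i}\simeq\qf{f_i,\ f_{i-1}e_if_i}.$$
Applying them in turn and cancelling $\qf{f_l}\simeq\qf{w_j}$, we find
$$\pi_j\simeq\qf{f_1e_2f_2,\ \ldots,\ f_{l-1}e_lf_l}.$$

Eliminating $f_2,\ldots,f_{l-1}$ from \eqref{eqn:chain} leaves the single equation
$$\sum_{i=1}^le_iZ_i^2=f_l,\qquad Z_1=y_2\cdots y_l,\quad Z_i=z_iy_{i+1}\cdots y_l\quad (i\ge2).$$
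The functions $Z_1,\ldots,Z_l,y_3,\ldots,y_l$ are obtained from the $y_i,z_i$ by an invertible monomial substitution. Hence
$$E_j=E_{j-1}(\varphi_j)(y_3,\ldots,y_l),$$
which is purely transcendental over $L_j$. The step $j=1$ alone contributes $2^n-2$ to the transcendence degree of $E_d/L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:noether}]
Apply Lemma~\ref{lemm:pad} to the set of Proposition~\ref{prop:main}. For the resulting set $S$, the form $q_S$ is isotropic over $K$ in every odd characteristic. In characteristic zero it is anisotropic, by Proposition~\ref{prop:aniso}.

Let $H$ be the group attached by Proposition~\ref{prop:group} to the system of Proposition~\ref{prop:system}. It does not depend on $k$. In every characteristic $\neq2$, the field $k(H)$ is purely transcendental over $L$, of transcendence degree at least $2^n-2$.

In odd characteristic, $k(H)$ is rational by Proposition~\ref{prop:tower}(1). In characteristic two it is rational by Kuniyoshi's theorem \cite{Kun}, which states that $k(P)$ is rational for every finite $p$-group $P$ and every field $k$ of characteristic $p$.

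In characteristic zero, $\pi$ is anisotropic over $L$ by Proposition~\ref{prop:tower}(2), so $\alpha\neq0$. By Proposition~\ref{prop:unram},
$$\rH^n_{nr}(k(H)/k,\bZ/2)\simeq\rH^n_{nr}(L/k,\bZ/2)\neq0.$$
Thus $k(H)$ is not retract rational.

Finally, $H$ embeds in a power of $D_4$. It is not abelian, since abelian groups have rational invariants over $\bC$. So it has class two and exponent four.
\end{proof}

\subsection*{Stable Witt rings}
An invariant quadratic form vanishes in the stable Witt ring of \cite[\S 7]{HT} exactly when its generic twist is hyperbolic. We use the same description in odd characteristic. The equivariant Witt ring of a $2$-group is determined by its representations, but its stable quotient is sensitive to the base field.

\begin{coro}
There is a surjection $H\to C_2^n$ for which the sum of squares on the regular representation of $C_2^n$, a stably Pfister form, vanishes in the stable Witt ring of $H$ in every odd characteristic, but not in characteristic zero.
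\end{coro}

\begin{proof}
The $a_i$ are among the variables of the system defining $H$. The characters of the $\sqrt{a_i}$ give the surjection, and the generic twist of the form is $\pi$ over $k(H)$. Apply Proposition~\ref{prop:tower} and (Q1).
\end{proof}

\subsection*{Notes on the literature}
Brosnan, Reichstein, and Vistoli \cite{BRV} proved that essential dimension cannot increase under reduction at a prime not dividing the order of the group. They conjectured equality over algebraically closed fields. For $2$-groups equality holds by \cite{KM}, so our examples do not affect that conjecture. Theorem~\ref{theo:quadric} shows, however, that a lift of a versal action need not be versal. Ambrosi and Valloni \cite{AV} study Noether's problem for $p$-groups under reduction at $p$ itself.

Reduction at a prime $p$ was used to detect $p$-torsion phenomena in characteristic zero by Bloch and Esnault \cite{BE}, and in rationality problems by Totaro \cite{Tot16}. The form in characteristic two that appears in Proposition~\ref{prop:aniso} is a quasilinear form, see \cite{Tot08}.

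The discriminant double cover of \eqref{eqn:rank4} is birational to the Kummer surface of $E_\lambda\times E_\mu$. Proposition~\ref{prop:lattes} is an elementary instance of the relation between isogenies and Brauer groups of such surfaces \cite{SZ}. The vanishing of Brauer classes on K3 surfaces under reduction was studied by Frei, Hassett, and V\'arilly-Alvarado \cite{FHV} and by Maulik and Tayou \cite{MT}. Auel and Suresh \cite{AS} constructed anisotropic forms over $\bC(x_1,\ldots,x_n)$ that are isotropic over all completions at discrete valuations.

The use of sums and intersections to generate arithmetic in Section~\ref{sect:words} follows von Staudt's constructions in projective geometry. Detecting irrationality by unramified symbols on quadric bundles goes back to Colliot-Th\'el\`ene and Ojanguren \cite{CTO}.

Our obstruction is available only in characteristic zero, and our constructions are specific to quadratic forms. This leaves two questions.

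\begin{ques}
Can Noether's problem for a $2$-group have different answers over $\overline{\bF}_p$ and $\overline{\bF}_{p'}$, for odd primes $p$ and $p'$?
\end{ques}

\begin{ques}
Does Theorem~\ref{theo:noether} have an analog for groups of odd order?
\end{ques}

\end{document}
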